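\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tri}{\operatorname{Tri}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Chirikov--Izrailev--Shepelyansky Law for the Kicked Rotor with Random Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a deterministic symmetric unitary band matrix multiplied by independent uniform phases. The main example is the quantum kicked rotor with random phases and kick strength $k$. We prove that its momentum spreads diffusively up to a time of order $k^2$ and then stalls, and that its localization length is asymptotic to $k^2/4$, half the classical diffusion constant. In this unit the eigenfunctions have the limiting envelope $e^{B(t)-|t|}$, where $B$ is a Brownian motion. The limit is universal: it holds for a general class of band matrices, and the unit is always the length over which the classical resistance equals one.
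\end{abstract}
\maketitle

\section{Introduction}
\subsection{Model and Results}
Let $(\zeta_x)_{x\in\Z}$ be independent and uniform on the unit circle, and write $\zeta$ for the corresponding diagonal matrix. We study the unitary operator
$$U:=\zeta S\qquad\text{on }\ell^2(\Z),$$
where $S$ is deterministic and \emph{$W$-banded} for an integer $W\ge1$. By this we mean that $S$ is unitary, $S_{xy}=S_{yx}$, and
\begin{equation}\label{eq:band}
|S_{xy}|\le e^{-|x-y|}\qquad\text{whenever }|x-y|>W.
\end{equation}
The \emph{kicked rotor with random phases} is the case where $S$ is multiplication by $e^{-ik\cos\vartheta}$, written in the Fourier basis. Then $S_{xy}=(-i)^{x-y}J_{x-y}(k)$, and one can take $W=\lceil4k\rceil$.

Our first result needs no further assumption. Below, $\|\cdot\|_{\rm tr}$ is the trace norm and the supremum is over Borel functions.

\begin{theorem}\label{thm:loc}
There are absolute constants $C,c>0$ such that for every $W$-banded $S$ and all finite intervals $I,J\subset\Z$,
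$$\E\sup_{|f|\le1}\|1_Jf(U)1_I\|_{\rm tr}\le C\sqrt{|I||J|}\,e^{-c\dist(I,J)/W^2}.$$
In particular, $U$ almost surely has a basis of exponentially decaying eigenfunctions.
\end{theorem}

The \emph{classical chain} associated with $U$ is the symmetric Markov chain $P_{xy}:=|S_{xy}|^2$. Our main result applies when this chain diffuses with steps of order $W$.

\begin{definition}[Diffusive]
A family of $W$-banded matrices, with $W\to\infty$, is diffusive if for some fixed $c_0\in(0,1)$ and $m_0\in\mathbb N$ the following hold.
\begin{enumerate}
\item[(D1)] $\sup_x\sum_yP_{xy}^2\le W^{-1+o(1)}$.
\item[(D2)] $\sum_{y\ge x+c_0W}P_{xy}\ge2c_0$ for all $x$, and $(P^{m_0})_{xy}\ge c_0/W$ whenever $|x-y|\le W$.
\item[(D3)] There is $h:\Z\to\R$ with $Ph=h$ and $|h(x)-x|\le W/c_0$, whose current
$$\ell:=\sum_{x\le0<y}P_{xy}\,(h(y)-h(x))$$
is at least $c_0W^2$.
\end{enumerate}
\end{definition}

The current is the same across every cut, and it is at most $CW^2$. Thus $\ell$ is the conductivity of the resistor network $P$: a long interval $I$ has resistance about $|I|/\ell$. If $P$ is translation invariant, then $\ell=D/2$, where $D=\sum_yy^2P_{0y}$ is the classical diffusion constant. We check in the appendix that the kicked rotor is diffusive as $k\to\infty$, with
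$$D=k^2/2,\qquad \ell=k^2/4.$$

We describe the eigenfunctions that are seen from the origin. Let $\Pi$ be the spectral resolution of $U$. Sample $\zeta$, then choose an eigenvalue $\lambda$ with probability $\Pi_{00}(\{\lambda\})$, and put $\psi:=\Pi(\{\lambda\})\delta_0/\Pi_{00}(\{\lambda\})$, so that $\psi(0)=1$. We call the resulting law $\Q$. Let $B$ be a standard two-sided Brownian motion, and set
$$X(t):=B(t)-|t|,\qquad \mu(dt):=\frac{e^{2X(t)}\,dt}{\int_\R e^{2X(s)}\,ds}.$$

\begin{theorem}\label{thm:main}
For any diffusive family, the following limits hold in law under $\Q$ as $W\to\infty$.
\begin{enumerate}
\item If $x_i/\ell\to t_i$ for distinct nonzero $t_1,\dots,t_m$, then
$$\big(|\psi(x_i)|^2\big)_{i\le m}\Longrightarrow\big(e^{2X(t_i)}g_i^2/\chi\big)_{i\le m}.$$
Here the $g_i$ are standard Gaussians, $\chi$ is chi-square with three degrees of freedom, and $X,\chi,g_1,\dots,g_m$ are independent.
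\item As random probability measures on $\R$,
$$\|\psi\|^{-2}\sum_x|\psi(x)|^2\delta_{x/\ell}\Longrightarrow\mu.$$
\end{enumerate}
\end{theorem}

So $|\psi(x)|$ has envelope $\exp(B(x/\ell)-|x|/\ell)$, and the localization length is $\ell$, with constant exactly one.

Our last result concerns the dynamics of the kicked rotor. For $T\ge1$, define the momentum distribution averaged over times of order $T$, and its second moment, by
$$p_T(y):=\frac1T\sum_{t\ge1}\Big(1-\frac1T\Big)^{t-1}\E|(U^t)_{y0}|^2,\qquad\Delta(T):=\sum_yy^2p_T(y).$$

\begin{theorem}\label{thm:dyn}
Consider the kicked rotor with random phases. There are absolute constants $C,c,k_0>0$ such that for all $k\ge k_0$ and $T\ge1$,
\begin{equation}\label{eq:stall}
c\min(k^2T,k^4)\le\Delta(T)\le C\min(k^2T,k^4).
\end{equation}
The limits $p_\infty$ and $\Delta(\infty)$ exist. As $k\to\infty$, the measure $\sum_yp_\infty(y)\delta_{4y/k^2}$ converges weakly to $\E\mu$, and
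$$\Delta(\infty)=(1+o(1))\,\frac{k^4}{16}\,\E\int t^2\mu(dt).$$
\end{theorem}

\subsection{Background and Motivation}
In the original kicked rotor the phases are quadratic, $\zeta_x=e^{-i\tau x^2/2}$. Casati, Chirikov, Izrailev and Ford \cite{CCIF} observed numerically that the quantum system follows the classical diffusion for a limited time only. Chirikov, Izrailev and Shepelyansky \cite{CIS} argued that this time and the localization length are both of order $D$, and Shepelyansky \cite{Sh} proposed the relation $\ell=D/2$. Fishman, Grempel and Prange \cite{FGP} connected the effect to Anderson localization. Replacing the quadratic phases by independent ones gives the standard statistical model of the problem. A field-theoretic treatment is in \cite{AZ}.

These predictions were a main reason for introducing random band matrices \cite{CMI}, and they lie behind the conjectured localization length $W^2$. A band matrix has about $W$ random variables per row, while $U$ has only one. In this respect $U$ is closer to the Anderson model.

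The physical theory says much more than the order of magnitude. Thouless \cite{Th} argued that a wire localizes at the length where its classical resistance is of order one. Fyodorov and Mirlin \cite{FM1,FM2} derived from a supersymmetric $\sigma$-model that an eigenfunction is a Gaussian field times a slowly varying envelope with a universal law. The mean profile of a single-channel wire was computed by Gogolin \cite{Go}. Theorems \ref{thm:main} and \ref{thm:dyn} establish this picture for $U$.

\subsection{Prior Mathematical Work}
For quadratic phases, Bourgain \cite{Bo} proved localization for weak kicks and most parameters. Shi and Wen \cite{SW} recently proved localization at every coupling for almost every parameter. To our knowledge, neither work determines how the localization length grows with $k$. For random phases, localization is known when $S$ is close to diagonal, near band edges, and for special five-diagonal matrices \cite{Jo,HJS}. See \cite{ABJ} for network models on strips and \cite{AJ} for lower bounds on the localization length of quantum walks.

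For Hermitian band matrices, Schenker \cite{Sc} introduced the strategy of pairing a lower bound on fluctuations with an a priori estimate. Drogin \cite{D1} used it to reach the scale $W^2$, up to a polynomial prefactor, and that paper is our starting point. Delocalization below this scale is due to Yau and Yin \cite{YY} and Erd\H{o}s and Riabov \cite{ER}. For the block Anderson model, Drogin \cite{D2} proved the upper bound $CW^2$, and Yin \cite{Y} determined the localization length up to factors $W^{\pm\epsilon}$. For Gaussian block matrices, Fan and Zou \cite{FZ} proved Poisson statistics, and Ghosal and Remy \cite{GR} constructed the joint limit of eigenvalues and mass profiles in the critical window. All of these works use full random blocks. Theorem \ref{thm:main} uses diagonal randomness only, and it gives the constant and the law of the eigenfunction in infinite volume.

Exponentials of Brownian motion were shown to describe eigenfunctions of single-channel Schr\"odinger operators by Rifkind and Vir\'ag \cite{RV} and Dumaz and Labb\'e \cite{DL}. For many channels, precise asymptotics were obtained in \cite{SB,BDR} by first sending the disorder to zero. Our model has no small coupling: each phase is uniformly distributed.

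\subsection{Proof Sketch}
We reveal the phases one at a time and set the unrevealed ones to zero. This is both a conditional expectation, as in Lloyd's model \cite{Ll}, and an absorbing boundary condition. Place a source in the revealed region, let $u$ be the wave it sends to the unrevealed sites, and let $Y=\|u\|^2$. The symmetry of $S$ implies that revealing the site $x$ changes $Y$ by
$$2\Re(d_xu_x^2),\qquad d_x\approx\zeta_x.$$
Hence $Y$ is a martingale with quadratic variation about $2\sum|u_x|^4$. A related martingale for the vertex reinforced jump process was used by Sabot and Zeng \cite{SZ}.

The wave occupies about $W$ sites, so by Cauchy--Schwarz the relative variance is at least $c/W$ for every $W$ steps. As in \cite{Sc,D1}, such fluctuations force fractional moments \cite{AM} to decay. This gives Theorem \ref{thm:loc}.

For Theorem \ref{thm:main} we compute the variance. Revealing a site acts on the squared entries of the scattering matrix as one step of Gaussian elimination for the Laplacian $1-P$, plus centered noise. Following the analysis of randomized elimination by Kyng and Sachdeva \cite{KS}, we bound the total noise in operator norm with a matrix martingale inequality. The quantum system then produces an approximate Cholesky factorization of the classical Laplacian. We deduce that over an interval $I$,
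$$\sum_{x\in I}|u_x|^4\approx2Y^2\times(\text{resistance of }I)\approx\frac{2Y^2|I|}{\ell}.$$
So $Y$ is asymptotically a geometric Brownian motion.

Finally, $Y$ is a quadratic form in the source, so $\E e^{-Y/2}$ is the characteristic function of a conditionally Gaussian field. After size-biasing at the origin, this field is close to a multiple of $\psi$. Theorem \ref{thm:dyn} needs one more ingredient, the monotonicity of $\Delta(T)/T$. We prove it by viewing absorption as a family of B\"uttiker probes \cite{Bu}.

\subsection{Further Directions and Open Questions}
\begin{enumerate}
\item \textbf{Other phases.} We use independence and uniformity throughout. Nothing here applies to quadratic phases, for which the law $\ell\approx D/2$ remains open.
\item \textbf{Broken time reversal.} For generic non-symmetric $S$, the localization length is expected to double. Our formula for the increments of $Y$ requires $S=S^T$.
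\item \textbf{Finer asymptotics.} Theorem \ref{thm:main} concerns distances of order $\ell$. We do not determine the decay rate as $|x|\to\infty$ at fixed $k$. One also expects $k^{-4}\Delta(sk^2)$ to converge to a universal function of $s$.
\end{enumerate}

\subsection{Notation and Conventions}
The constants $C,c>0$ may change from line to line and never depend on $W$. Intervals are sets of integers, and we ignore rounding. For operators, $\Re$ is the Hermitian part and $\|\cdot\|$ is the operator norm.

An event is \emph{overwhelming} if its complement has probability $O(W^{-K})$ for every $K$. We write $Z\prec Z'$, or $Z=O_\prec(Z')$, if $|Z|\le W^\epsilon Z'$ is overwhelming for every $\epsilon>0$, uniformly in the indices involved. A quantity is \emph{negligible} if it is $O(e^{-cW})$. Negligible terms will only be multiplied by powers of $W$, and we usually omit them.

\section{Elimination and A Priori Estimate}
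Write $\zeta_x=\eta_x^2$ with the $\eta_x$ independent and uniform. For a finite set $A\subset\Z$, let $\cF_A:=\sigma(\eta_x:x\in A)$, let $\zeta^A:=\zeta1_A$, and define
$$G^A:=(S^*-\zeta^A)^{-1}=S(1-\zeta^AS)^{-1},\qquad\Gamma^A:=\Re(1+2\zeta^AG^A).$$
The inverse exists almost surely, since $\det(1-\zeta^AS)$ is a polynomial equal to $1$ at the origin. Let $R^A$ be the restriction of $G^A$ to $A^c\times A^c$. A \emph{source} is a vector $\varphi=(\eta_x\alpha_x)_x$ with $\alpha$ real, deterministic and finitely supported. For a source supported in $A$ we put
$$u^A:=1_{A^c}G^A\varphi,\qquad Y^A:=\|u^A\|^2.$$

\begin{proposition}[Elimination]\label{prop:elim}
The following hold.
\begin{enumerate}
\item $G^A$ is symmetric, $R^A$ is unitary, and with $H^A:=1+\zeta^AG^A$,
\begin{equation}\label{eq:ward}
\Gamma^A=(G^A)^*1_{A^c}G^A=H^A1_{A^c}(H^A)^*.
\end{equation}
In particular $Y^A=\langle\varphi,\Gamma^A\varphi\rangle$, and $\Gamma^A_{yy}=1$ for $y\notin A$.
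\item For $x\notin A$, let $d_x:=\zeta_x/(1-\zeta_xG^A_{xx})$. Then
\begin{equation}\label{eq:update}
G^{A\cup x}_{yz}=G^A_{yz}+d_xG^A_{yx}G^A_{xz},\qquad Y^{A\cup x}=Y^A+2\Re\big(d_x(u^A_x)^2\big).
\end{equation}
If $|G^A_{xx}|<1$, then averaging over $\zeta_x$ gives $\E d_x=\E d_x^2=0$ and $\E|d_x|^2=(1-|G^A_{xx}|^2)^{-1}$.
\item The measure $\E[\Pi(d\lambda)\,|\,\cF_A]$ consists of finitely many atoms and the density $\Gamma^A(\bar\lambda\zeta)$ with respect to the uniform measure. For $y\notin A$, its $(y,y)$ entry is the uniform measure.
\end{enumerate}
\end{proposition}

\begin{proof}
$G^A$ is symmetric because $S^*$ is. For any diagonal contraction $\zeta$ such that $G=(S^*-\zeta)^{-1}$ exists, multiplying out gives
\begin{equation}\label{eq:ward2}
\Re(1+2\zeta G)=G^*(1-|\zeta|^2)G=(1+\zeta G)(1-|\zeta|^2)(1+\zeta G)^*.
\end{equation}
This is \eqref{eq:ward}. Restricting to $A^c$ shows that $R^A$ is an isometry, hence unitary by symmetry.

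The first formula in \eqref{eq:update} is the rank-one resolvent formula. It gives $H^{A\cup x}_{yz}=H^A_{yz}+d_xH^A_{yx}G^A_{xz}$. Since $\zeta\bar\varphi=\varphi$ and $G^A$ is symmetric, we have $\langle\varphi,H^A\delta_x\rangle=u^A_x$, and the second formula follows. The moments of $d_x$ are read off from its geometric series.

For $t\ge0$, the entries of $U^t$ are absolutely convergent power series in $\zeta$, so $\E[U^t|\cF_A]=(\zeta^AS)^t$. The finite rank contraction $\zeta^AS$ is the orthogonal sum of a finite unitary matrix and an operator of spectral radius less than one. Summing the Fourier series gives (3).
\end{proof}

By (3) and rotation invariance, $\E\Gamma^A_{yy}\le1$. Averaging over the signs of the $\eta_x$, with $\zeta$ fixed, then gives $\E Y^A\le\|\alpha\|^2$.

\begin{proposition}[A Priori Estimate]\label{prop:apriori}
For any contraction $K$ and vectors $v,w$,
\begin{equation}\label{eq:kolm}
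\int_{|z|=1}|\langle v,(1-zK)^{-1}w\rangle|^{1/2}\,|dz|\le C\|v\|^{1/2}\|w\|^{1/2}.
\end{equation}
If $A\subset A'$ and $\varphi$ is any $\cF_A$-measurable vector, then
\begin{equation}\label{eq:sandwich}
|(G^A\varphi)_y|^{1/2}\le\E\big[|(G^{A'}\varphi)_y|^{1/2}\,\big|\,\cF_A\big]\le C\|1_{A^c}G^A\varphi\|^{1/2}.
\end{equation}
The first inequality holds for all $y$, and the second for $y\notin A$.
\end{proposition}

\begin{proof}
The first bound is Kolmogorov's inequality. For $v=w$, the function $F(z)=\langle v,(1-zK)^{-1}v\rangle$ has nonnegative real part, so $|F|^{1/2}\le\sqrt2\Re F^{1/2}$, and we use the mean value property. The general case follows by polarization.

The first inequality in \eqref{eq:sandwich} is subharmonicity in each new phase. For the second, note that on $A^c$ we have $G^{A'}\varphi=(1-R^A\zeta^{A'\setminus A})^{-1}1_{A^c}G^A\varphi$. Rotate the phases in $A'\setminus A$ together and apply \eqref{eq:kolm}.
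\end{proof}

\section{Fluctuations Lower Bound and Proof of Theorem \ref{thm:loc}}
\begin{lemma}\label{lem:step}
For $x\notin A$, with the convention $0/0=0$,
$$\E\big[(Y^{A\cup x})^{1/4}\,\big|\,\cF_A\big]\le(Y^A)^{1/4}-c\,|u^A_x|^4(Y^A)^{-7/4}.$$
\end{lemma}

\begin{proof}
Let $Y(z)$ be the expression for $Y^{A\cup x}$ in \eqref{eq:update}, with $\zeta_x$ replaced by a point $z$ of the disc. It is harmonic, and it is nonnegative by \eqref{eq:ward2}. So the mean of $Y(z)^{1/4}$ over $|z|=1$ is at most its mean over $|z|=1/2$.

On the smaller circle, $Y(z)$ has mean $Y^A$ and first Fourier coefficient $(u^A_x)^2/2$. Hence $(Y^A-Y(z))_+$ has mean at least $|u_x^A|^2/4$. Now apply the inequality $s^{1/4}\le1+(s-1)/4-c(1-s)_+^2$ to $s=Y(z)/Y^A$.
\end{proof}

\begin{proposition}\label{prop:decay}
Suppose the source is supported in an interval $I$, and $A$ contains every site within distance $n$ of $I$. Then $\E(Y^A)^{1/4}\le2\|\alpha\|^{1/2}e^{-cn/W^2}$.
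\end{proposition}

\begin{proof}
We may assume that $\|\alpha\|=1$, and, after enlarging $W$, that $W$ exceeds an absolute constant. Let $B_n$ be the $n$-neighborhood of $I$. By Lemma \ref{lem:step} it suffices to treat $A=B_n$. Let $f(n):=\E(Y^{B_n})^{1/4}$, and put $f(n):=1$ for $n<0$. This function is nonincreasing.

Write $u,Y$ for the quantities associated with $B_n$, and $\E_n$ for expectation given $\cF_{B_n}$. Reveal the $2W$ sites of $B_{n+W}\setminus B_n$ in order, and let $u',Y'$ be the values just before $x$ is revealed. H\"older's inequality, \eqref{eq:sandwich} and Lemma \ref{lem:step} give
$$\E_n\big[|u'_x|^4(Y')^{-7/4}\big]\ge\frac{(\E_n|u'_x|^{1/2})^8}{(\E_n(Y')^{1/4})^7}\ge|u_x|^4Y^{-7/4}.$$
Let $Y_{\rm far}$ be the squared norm of $u$ outside $B_{n+W}$. By Cauchy--Schwarz, the sum of the right side over $x$ is at least
$$\frac{(Y-Y_{\rm far})^2}{2WY^{7/4}}\ge\frac{Y^{1/4}-2Y_{\rm far}^{1/4}}{2W}.$$

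To bound $Y_{\rm far}$, write $u=1_{B_n^c}Sv$, where $v=(1-\zeta^{B_n}S)^{-1}\varphi$ is supported in $B_n$. We have $\E|v_x|^{1/2}\le Cf(\dist(x,I)-1)$. For $x\notin I$ this is \eqref{eq:sandwich}. For $x\in I$ it follows from \eqref{eq:kolm}, on rotating all the $\eta_y$ together. Using \eqref{eq:band}, we arrive at
$$f(n+W)\le\Big(1-\frac cW\Big)f(n)+\frac{Ce^{-W/2}}W\sum_{j\ge0}e^{-j/2}f(n-j-1).$$
For small $c'$, the bound $f(n)\le2e^{-c'n/W^2}$ is trivial when $n<W$, and this recursion propagates it to all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
We may assume $I\cap J=\emptyset$. Let $A=B_n$ with $n=\dist(I,J)-1$, and let $\Theta:=\Tr1_I\Gamma^A$. Take $\alpha=1_I$. Given $\zeta$, the signs of the $\eta_x$ are independent and uniform, and under them $Y^A$ has mean $\Theta$ and second moment at most $3\Theta^2$. Therefore $\E\Theta^{1/4}\le C\E(Y^A)^{1/4}$. Since $\E\Theta\le|I|$, H\"older's inequality and Proposition \ref{prop:decay} give
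\begin{equation}\label{eq:half}
\E\Theta^{1/2}\le(\E\Theta^{1/4})^{2/3}(\E\Theta)^{1/3}\le C|I|^{1/2}e^{-cn/W^2}.
\end{equation}

Let $F$ be the set of atoms in Proposition \ref{prop:elim}(3). Almost surely $1_J\Pi(F)=0$. Put $w(\lambda):=(\Theta(\bar\lambda\zeta)+\epsilon)^{1/2}$. For all $|f|\le1$,
$$\|1_Jf(U)1_I\|_{\rm tr}^2\le\int_{F^c}w\,\Tr(1_J\,d\Pi)\cdot\int_{F^c}w^{-1}\Tr(1_I\,d\Pi).$$
Given $\cF_A$, the two factors have means at most $|J|\int w$ and $\int w$, where we integrate against the uniform measure. By Cauchy--Schwarz, and letting $\epsilon\to0$, the expectation in the theorem is at most $|J|^{1/2}\E\Theta^{1/2}$.

Taking $I$ and $J$ to be single sites shows that $\sup_f|f(U)_{yx}|$ almost surely decays exponentially in $y$. So the orbit of each $\delta_x$ is precompact, the spectrum is pure point, and each $\Pi(\{\lambda\})\delta_x$ decays exponentially.
\end{proof}

We record two consequences of Proposition \ref{prop:decay}. For every finite $A$,
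\begin{equation}\label{eq:green}
\E|G^A_{yx}|^{1/2}\le Ce^{-c|x-y|/W^2},\qquad\E(\Gamma_{00}^A)^{1/2}\le Ce^{-cn/W^2}\quad\text{if }A\supset[-n,n].
\end{equation}
For the first bound, enlarge $A$ so that it contains the largest interval centered at $x$ that misses $y$, and use both halves of \eqref{eq:sandwich}. The second is proved as in \eqref{eq:half}.

\section{Comparison with the Classical Chain}
From now on the family is diffusive and $W$ is large. Set
$$N:=W^3,\qquad\theta:=W^{-1/5}.$$
We reveal the sites from left to right, starting at $-N$. At \emph{time} $x$ the revealed set is $A_x:=[-N,x)$, and $\E_x$ denotes expectation given $\cF_{A_x}$. Write $R(x):=R^{A_x}$ and $P(x)_{yz}:=|R(x)_{yz}|^2$. Then $P(x)$ is symmetric and stochastic, and $P(-N)=P$. Define
$$L_{yx}:=R(x)_{yx},\qquad\gamma_x:=1-|L_{xx}|^2,\qquad b_{yx}:=|L_{yx}|^2/\gamma_x\quad(y\notin A_{x+1}).$$
Almost surely $\gamma_x>0$. Indeed, by (D2) there is $y>x$ with $S_{yx}\ne0$, and then $L_{yx}$ is a nonzero rational function of the phases. Note that $\sum_yb_{yx}=1$.

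By \eqref{eq:update}, for $y,z\notin A_{x+1}$,
\begin{align*}
P(x+1)_{yz}&=P(x)_{yz}+\gamma_xb_{yx}b_{zx}+\Xi(x)_{yz},\\
\Xi(x)_{yz}&:=2\Re\big(d_x\overline{R(x)_{yz}}L_{yx}L_{zx}\big)+(|d_x|^2-\gamma_x^{-1})|L_{yx}|^2|L_{zx}|^2,
\end{align*}
and $\E_x\Xi(x)=0$. Without $\Xi$, this is one step of Gaussian elimination for $1-P(x)$.

As matrices, $b$ and $\Xi(x)$ are extended by zero and restricted to the indices $[-N,2N]$. Thus $b$ is strictly lower triangular. Let $\gamma:=\diag(\gamma_x)$ and $\cM(n,n'):=\sum_{n\le x<n'}\Xi(x)$. Summing the recursion gives, for $I=[n,n')$,
\begin{equation}\label{eq:chol}
(1-P(n))_{II}=(1-b_{II})\gamma(1-b_{II})^T+\cM(n,n')_{II}.
\end{equation}
It also gives, for $x<\min(y,n)$,
\begin{equation}\label{eq:quad}
\gamma_xb_{yx}=P_{yx}+\sum_{x'<x}\gamma_{x'}b_{yx'}b_{xx'}+\cM(-N,n)_{yx}.
\end{equation}

A \emph{wave} started at time $n_0$ is an adapted sequence $u(x)\in\ell^2(A_x^c)$, $x\ge n_0$, such that
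$$u_y(x+1)=u_y(x)+d_xu_x(x)L_{yx}.$$
We write $a_x:=|u_x(x)|^2$, so that
\begin{equation}\label{eq:drift}
\E_x|u_y(x+1)|^2=|u_y(x)|^2+b_{yx}a_x.
\end{equation}
The vectors $u^{A_x}$ form a wave. So does $R(x)w$, for a fixed $w$ supported in $[y,\infty)$ and times $x\le y$. We always stop a wave once its squared norm exceeds a fixed constant.

\begin{definition}[Good time]
The time $x$ is good if
\begin{enumerate}
\item[(G1)] $\sum_{y>x+W}\sum_{z\notin A_x}|R(x)_{yz}-S_{yz}|\le e^{-W/4}$;
\item[(G2)] $|R(x)_{yz}|\le\theta$ for all $y,z\ge x$;
\item[(G3)] $\sum_{z\ge y+c_0W}P(x)_{yz}\ge c_0$ for all $y\ge x$.
\end{enumerate}
\end{definition}

At a good time, $|d_x|\le2$, and the entries $R(x)_{yz}$ with $y,z\ge x$ and $|y-z|>W$ are negligible. We also have the following Poincar\'e inequality, which is proved in the appendix.

\begin{lemma}\label{lem:poincare}
Let $n$ be good, let $1\le\kappa\le W$, and let $g$ be real and supported in $[n,n+\kappa W)$. Put $\cE(g):=\langle g,(1-P(n))g\rangle$. Then $\|g\|^2\le C\kappa^3\cE(g)$. Moreover, for each interval $J\subset[n,\infty)$ with $|J|\le4W$,
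$$\sum_{y\in J}(g_y-\bar g_J)^2\le C\cE(g),$$
where $\bar g_J$ is the mean of $g$ on $J$.
\end{lemma}

\begin{proposition}\label{prop:good}
With overwhelming probability every time in $[-N,N]$ is good. Moreover, for times in this range:
\begin{enumerate}
\item $\|\cM(n,n')\|\prec\theta$ and $\|b\|\prec1$.
\item If a wave has initial intensities $\pi(y)=|u_y(n_0)|^2$ with $\sum_{y\ge n_0}\pi(y)^2\prec W^{-1}$, then
$$|u_y(x)|^2\prec\pi(y)+W^{-1}\qquad\text{for all }y\ge x.$$
\item $P(x)_{yz}\prec P_{yz}+W^{-1}$ for all $y,z\ge x$.
\end{enumerate}
\end{proposition}

\begin{proof}
The time $-N$ is good. Fix $n\le N$ and work on the event that all earlier times are good. We prove (1)--(3) up to time $n$, and we show that $n$ is good with overwhelming probability. A union bound over $n$ then finishes the proof. All martingales are stopped at the first time that is not good, and we keep only the columns $x<n$ of $b$. The standard inequalities that we use are collected in Section \ref{sec:tools}.

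\smallskip\noindent\emph{Step 1: tails.} With $A=A_n$, we have
$$R(n)_{yz}-S_{yz}=S_{yA}\zeta^A(1-S_{AA}\zeta^A)^{-1}S_{Az}.$$
By \eqref{eq:kolm} and \eqref{eq:band}, the square root of the sum in (G1) has mean at most $CWe^{-W/2}$. So (G1) is overwhelming.

\smallskip\noindent\emph{Step 2: occupation bound.} We claim that for any wave and any interval $J=[j,j+2W)$,
\begin{equation}\label{eq:l1}
\sum_{x\in J}a_x\prec1.
\end{equation}
Let $F(y):=\min(y-j,3W)$ for $y\ge j$, and $F(y):=3W$ for $y<-N$. The process $\sum_yF(y)|u_y(x)|^2$ takes values in $[0,CW]$. By \eqref{eq:drift} and (G3), its drift at time $x\in J$ is
$$a_x\sum_yb_{yx}(F(y)-F(x))\ge c_0^2Wa_x.$$
Hence $\E_x\sum_{x'\in J,\,x'\ge x}a_{x'}\le C$ for every $x$. Iterating this gives $\E(\sum_Ja_x)^q\le q!\,C^q$, which proves \eqref{eq:l1}.

For the wave $R(x)\delta_y$ we have $a_x=|L_{yx}|^2$. So the row sums of $b$ are $\prec1$. The column sums are at most $1$, and therefore $\|b\|\prec1$.

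\smallskip\noindent\emph{Step 3: the noise.} Let $\Lambda:=\diag(L_{yx})_{y>x}$, so that $\|\Lambda\|\le\theta$. The first term of $\Xi(x)$ is $Z+Z^*$, where $Z=d_x\Lambda\overline{R(x)}\Lambda$. Since $\|R(x)\|=1$, both $ZZ^*$ and $Z^*Z$ are at most $4\theta^2|\Lambda|^2$. The second term is a bounded multiple of $ww^T$, where $w_y=|L_{yx}|^2$. Here $\|w\|_2^2\le\theta^2$ and $ww^T\le\diag(w)=|\Lambda|^2$. Thus
$$\Xi(x)^2\le C\theta^2\diag(|L_{yx}|^2)_{y>x}.$$
By Step 2, the predictable variation of $\cM$ has norm $\prec\theta^2$. The matrix Freedman inequality \eqref{eq:freedman} now gives (1).

\smallskip\noindent\emph{Step 4: smoothing.} We claim that, simultaneously for all vectors $f$,
\begin{equation}\label{eq:smooth}
\|bf\|_2\prec W^{-1/2}\|f\|_1+\theta\|f\|_2.
\end{equation}
Let $\Tri$ be the map that keeps the entries $(y,x)$ with $x<\min(y,n)$. It increases the operator norm by a factor of at most $C\log W$. Write $\cM=\cM(-N,n)$.

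Partition the rows into intervals $J=[j,j+W)$, and let $I:=[j-W,j+W)\cap[-N,n)$. By \eqref{eq:chol}, Lemma \ref{lem:poincare} and Step 3, we have $\|(1-b_{II})^{-1}\|\le C$. For $y\in J$, equation \eqref{eq:quad} says that the vector $\beta_x=\gamma_xb_{yx}$ satisfies
$$((1-b_{II})\beta)_x=(P+\cM)_{yx}\qquad\text{for }x\in I,\ x<y.$$
Since $b_{II}$ is lower triangular, it follows that
$$(b\gamma)_{JI}=\Tri\big[(P+\cM)_{JI}(1-b_{II})^{-T}\big].$$
Let $b'$ be the contribution of $P$ to $b$ in this formula. It has bandwidth at most $2W$, and by (D1) its rows have $\ell^2$ norm $\prec W^{-1/2}$. Each column lies in at most two of the intervals $I$, so $\|b-b'\|\prec\theta$. Substituting this back into \eqref{eq:quad} gives
$$\big\|b\gamma-\Tri\big(P+b'\gamma(b')^T\big)\big\|\prec\theta.$$
The matrix $b'\gamma(b')^T$ has bandwidth $O(W)$ and entries $\prec W^{-1}$. Hence the columns of $P+b'\gamma(b')^T$ have $\ell^2$ norm $\prec W^{-1/2}$, which proves \eqref{eq:smooth}.

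\smallskip\noindent\emph{Step 5: waves.} For a wave as in (2), the scalar martingale bound \eqref{eq:azuma} gives
\begin{equation}\label{eq:point}
|u_y(x)|^2\prec\pi(y)+(ba)_y+W^{-10}\qquad(x\le y).
\end{equation}
Let $m$ be the largest $\ell^2$ norm of $a$ on an interval of length $W$. Since $b$ has bandwidth $W$, the bounds \eqref{eq:l1}, \eqref{eq:smooth} and \eqref{eq:point} give $m\prec W^{-1/2}+\theta m$. So $m\prec W^{-1/2}$.

Applied to the wave $R(x)\delta_y$, this shows that the rows of $b$ have $\ell^2$ norm $\prec W^{-1/2}$. For a general wave, Cauchy--Schwarz then gives $(ba)_y\prec W^{-1}$, which proves (2). Statement (3) is the case $u(x)=R(x)\delta_z$. By (D1) it gives $|R(n)_{yz}|\prec W^{-1/4}$, so (G2) holds at time $n$.

\smallskip\noindent\emph{Step 6: forward jumps.} Fix $y\ge n$ and let $w$ be the restriction of $S\delta_y$ to $[y+c_0W,\infty)$. Then $\|w\|^2\ge2c_0$, and
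$$\langle w,R(n)\delta_y\rangle=\|w\|^2+\sum_{x<n}d_xL_{yx}(R(x)\bar w)_x.$$
Only the terms with $x\ge y-W$ matter. By (G2), \eqref{eq:l1} for the wave $R(x)\bar w$, and \eqref{eq:azuma}, the sum is $O_\prec(\theta)$. So the norm of $R(n)\delta_y$ on $[y+c_0W,\infty)$ is at least $\|w\|-o(1)$, which gives (G3).

Indices $y>n+W$ are covered by (G1), so the union bounds in this proof are over polynomially many events.
\end{proof}

The first bound in \eqref{eq:green} shows that there is almost no leakage to the left. With overwhelming probability, at all times $x\le N$,
\begin{equation}\label{eq:leak}
\sum_{z<-N}\ \sum_{|y|\le N/2}|G^{A_x}_{zy}|\quad\text{is negligible}.
\end{equation}

\section{Exact Size of the Fluctuations}
Let $\kappa:=W^{1/100}$, and let $I=[n,n')\subset[-N/4,N/4]$ have length $\kappa W$. Fix a source supported in $A_n$, and write $u(x):=u^{A_x}$ and $Y_x:=\|u(x)\|^2$.

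\begin{lemma}\label{lem:clock}
Fix $K>0$. Consider an $\cF_{A_n}$-measurable event on which $n$ is good and $Y_n\le K$. Suppose that on this event $|u_y(n)|^2\prec W^{-1}$ for all $y$, and that the mass of $u(n)$ outside $[n,n+W]$ is negligible. Stop $Y$ at the first time $x\ge n$ that is not good or has $Y_x>K+1$. Then, on this event, stopping does not occur by time $n'$ with overwhelming probability, and
$$|Y_{n'}-Y_n|\prec\sqrt{\kappa/W},\qquad\E_n(Y_{n'}-Y_n)^2=\frac{4|I|}{\ell}Y_n^2+O_\prec\Big(\frac{\sqrt\kappa}W\Big).$$
\end{lemma}

The main term has order $\kappa/W$, so the error is smaller by a power of $W$.

\begin{proof}
We stop all processes at the same time as $Y$. Every random variable below is then bounded by a power of $W$, so $\prec$ bounds pass through $\E_n$.

By Proposition \ref{prop:good}(2), $|u_y(x)|^2\prec W^{-1}$ for $y\ge x$. The bound on $|Y_{n'}-Y_n|$ follows from \eqref{eq:update} and \eqref{eq:azuma}, and it shows that stopping is unlikely. Also, by \eqref{eq:update},
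\begin{equation}\label{eq:qv}
\E_n(Y_{n'}-Y_n)^2=2\,\E_n\sum_{x\in I}a_x^2/\gamma_x=2\,\E_n\|a\|^2+O_\prec(W^{-1}).
\end{equation}
Here and below, vectors and matrices are indexed by $I$. Define
$$\pi_y:=|u_y(n)|^2,\qquad v:=\pi+ba,\qquad\xi:=a-v.$$
The entries of $\pi,a,v,\xi$ are $\prec W^{-1}$, and $\E_n\xi=0$ by \eqref{eq:drift}.

\smallskip\noindent\emph{Step 1: $b$ is nearly determined at time $n$.} Let $V$ be the lower triangular Cholesky factor of $(1-P(n))_{II}$. It is $\cF_{A_n}$-measurable, and $\|V^{-1}\|^2\le C\kappa^3$ by Lemma \ref{lem:poincare}. By \eqref{eq:chol}, the matrix $V^{-1}(1-b)\gamma^{1/2}$ is the Cholesky factor of $1-V^{-1}\cM(n,n')V^{-T}$. So Lemma \ref{lem:chol} and Proposition \ref{prop:good}(1) give
$$\|V-(1-b)\|\prec\kappa^3\theta.$$
Let $-\bar b$ be the strictly lower triangular part of $V$. Then $\|b-\bar b\|\prec\kappa^3\theta$ as well.

Row $y$ of $\bar b$ is obtained by applying the inverse of a leading block of $V$ to part of column $y$ of $P(n)$. That column has $\ell^2$ norm $\prec W^{-1/2}$, by Proposition \ref{prop:good}(3). Therefore $\|\bar b\|_{HS}^2\prec\kappa^4$.

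\smallskip\noindent\emph{Step 2: $\xi$ averages out.} We claim that, for $\cF_{A_n}$-measurable unit vectors $f\in\R^I$,
\begin{equation}\label{eq:avg}
\E_n\langle f,\xi\rangle^2\prec\kappa\theta^{2/3}/W.
\end{equation}
The quantity $\langle f,\xi\rangle$ is a sum of the martingale differences
$$2\Re(d_xu_x(x)q_x)+(|d_x|^2-\gamma_x^{-1})\gamma_xa_x(b^Tf)_x,\qquad q_x:=\sum_{y>x}f_y\overline{u_y(x)}R(x)_{yx}.$$
The second terms contribute $O_\prec(W^{-2})$ to the variance, because $\|b\|\prec1$. For the first terms it suffices to show that $\sum_x|q_x|^2\prec\kappa\theta^{2/3}$.

Split $I$ into blocks $[x_0,x_0+m)$ with $m=\theta^{-2/3}$. For $x$ in such a block, let
$$\tilde q_x:=\sum_{y\ge x_0}f_y\overline{u_y(x_0)}R(x_0)_{yx}.$$
By unitarity, the sum of $|\tilde q_x|^2$ over the block is at most $\sum_yf_y^2|u_y(x_0)|^2\prec W^{-1}$. To pass from $\tilde q_x$ to $q_x$, we remove at most $m$ terms and then update $u$ and $R$ at most $m$ times. Each removed term is $O_\prec(\theta W^{-1/2})$. Each update also changes the sum by $O_\prec(\theta W^{-1/2})$, by Cauchy--Schwarz, since the columns of $R$ are unit vectors with entries at most $\theta$.

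So a block contributes $O_\prec((1+m^3\theta^2)/W)=O_\prec(W^{-1})$ to $\sum_x|q_x|^2$. There are $\kappa W/m$ blocks, and this proves \eqref{eq:avg}. The bound on $\sum_x|q_x|^2$ is pathwise, so it is uniform in $f$.

Now let $\bar v:=V^{-1}\pi$. Since $(1-b)v=\pi+b\xi$, we have
$$V(v-\bar v)=\bar b\xi+(b-\bar b)\xi+(V-1+b)v.$$
Applying \eqref{eq:avg} to the rows of $\bar b$ and using Step 1,
\begin{equation}\label{eq:vbar}
\E_n\|v-\bar v\|^2\prec\kappa^{10}\theta^{2/3}/W\le W^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 3: the fourth moment.} Fix $y\in I$. For $n\le x\le y$, let $z=u_y(x)$ and $s=\pi_y+\sum_{n\le x'<x}b_{yx'}a_{x'}$. Because $\E_xd_x=\E_xd_x^2=0$, the drift of
$$|z|^4-4|z|^2s+2s^2$$
at time $x$ is $O(|z||e|^3+|e|^4)$, where $e=u_x(x)L_{yx}$. These errors sum over $x$ to $O_\prec(\theta W^{-2})$. The process starts at $-\pi_y^2$ and ends at $a_y^2-4a_yv_y+2v_y^2$. Summing over $y$ gives
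$$\E_n\big[\|a\|^2-4\langle a,v\rangle+2\|v\|^2\big]=O_\prec(W^{-1}).$$
We now use \eqref{eq:vbar}, the identity $\E_na=\E_nv$, and the measurability of $\bar v$. They give
\begin{equation}\label{eq:gauss}
\E_n\|a\|^2=2\|\bar v\|^2+O_\prec(\sqrt\kappa/W).
\end{equation}

\smallskip\noindent\emph{Step 4: the resistance.} With $\cE$ as in Lemma \ref{lem:poincare}, and $g$ ranging over functions supported in $I$,
$$\|\bar v\|=\big\langle\pi,(VV^T)^{-1}\pi\big\rangle^{1/2}=\sup_g\frac{\langle\pi,g\rangle}{\cE(g)^{1/2}}.$$
Let $f$ vanish outside $I$, equal $h(n')-h(y)$ for $y\in[n+2W,n']$, and be constant on $[n,n+2W]$. By (G1), \eqref{eq:leak} and $Ph=h$, on $[n,\infty)$ we have
$$(1-P(n))f=\rho_1+\rho_2.$$
Here $\rho_1$ is supported within distance $W$ of $n+2W$, and $\rho_2$ within distance $W$ of $n'$. Both are bounded by $CW$. The total mass of $\rho_1$ is the current across a cut in the middle of $I$, which is $\ell$. Hence
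$$\cE(f)=\langle f,\rho_1+\rho_2\rangle=\ell|I|+O(W^3).$$

The vector $\pi-Y_n\rho_1/\ell$ is supported in $[n,n+3W]$, has total mass zero, and has norm $\prec W^{-1/2}$. By Lemma \ref{lem:poincare}, its pairing with $g$ is $O_\prec(W^{-1/2})\cE(g)^{1/2}$. The same holds for $Y_n\rho_2/\ell$, because $g$ vanishes on $[n',n'+W]$. Finally, the supremum of $\langle\rho_1+\rho_2,g\rangle/\cE(g)^{1/2}$ is $\cE(f)^{1/2}$. Therefore
$$\|\bar v\|=\frac{Y_n}\ell\cE(f)^{1/2}+O_\prec(W^{-1/2}),\qquad\|\bar v\|^2=\frac{|I|}\ell Y_n^2+O_\prec\Big(\frac{\sqrt\kappa}W\Big).$$
Together with \eqref{eq:qv} and \eqref{eq:gauss}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Let $x_0=t_0=0$, and let $x_1,\dots,x_m$ be as in the theorem. Fix $M>1+\max|t_i|$, let $A:=[-N,M\ell]$, and put $Z(t):=e^{2B(t)-2t}$.

\begin{proposition}\label{prop:gbm}
For fixed real $\alpha_0,\dots,\alpha_m$, let $\varphi=\sum_i\alpha_i\eta_{x_i}\delta_{x_i}$. Then
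$$\E e^{-Y^A/2}\longrightarrow\E\exp\Big(-\frac12\sum_i\alpha_i^2\frac{Z(M)}{Z(t_i)}\Big).$$
\end{proposition}

\begin{proof}
Define $u(x)$ and $Y_x$ using the part of $\varphi$ that lies in $A_x$. Each $\Gamma^{A_x}_{x_ix_i}$ is a nonnegative martingale started at $1$, and $Y_x\le C\sum_i\Gamma^{A_x}_{x_ix_i}$. So $\Prb(\max_xY_x>K)\le C/K$. We work until $Y$ exceeds $K$, and we let $K\to\infty$ at the end.

Between the sites $x_i$, the process $u$ is a wave. At a good time $x=x_i$, formula \eqref{eq:update} gives
\begin{align*}
u_y(x+1)&=u_y(x)+\Big(d_xu_x(x)+\frac{\alpha_i\eta_x}{1-\zeta_xL_{xx}}\Big)L_{yx},\\
Y_{x+1}&=Y_x+\alpha_i^2+O(|u_x(x)|+|u_x(x)|^2+\theta).
\end{align*}
Apply Proposition \ref{prop:good}(2) and (3) after each of the finitely many sites $x_i$. This gives $|u_y(x)|^2\prec W^{-1}+\sum_iP_{yx_i}$ for $y\ge x$, where the sum is over $x_i<x$. The mass of $u(x)$ outside $[x,x+W]$ is negligible, by (G1) and \eqref{eq:leak}.

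Three things follow. First, $Y$ jumps by $\alpha_i^2+o(1)$ at $x_i$. Second, it changes by $O_\prec(\sqrt{\kappa/W})$ on any interval of length at most $\kappa W$ that avoids the $x_i$. Third, Lemma \ref{lem:clock} applies to every interval of length $\kappa W$ that avoids the $x_i$ and starts at least $2W$ after the preceding one.

By continuity we may replace $t_i$ by $x_i/\ell$ in the limiting expression. Let
$$F(t,y):=\E\exp\Big(-\frac y2\frac{Z(M)}{Z(t)}-\frac12\sum_{t_i>t}\alpha_i^2\frac{Z(M)}{Z(t_i)}\Big).$$
Between the $t_i$ this function solves $\partial_tF+2y^2\partial_y^2F=0$, and its derivatives are bounded for $0\le y\le K+1$. It also satisfies $F(t_i-,y)=F(t_i,y+\alpha_i^2)$ and $F(M,y)=e^{-y/2}$.

By Taylor expansion and Lemma \ref{lem:clock}, the expected increment of $F(x/\ell,Y_x)$ over an interval as in the third point is $o(\kappa/W)$. Between $\min_ix_i$ and $M\ell$ we use $O(W/\kappa)$ such intervals. The sites $x_i$ and the boundedly many short intervals that remain contribute $o(1)$. Summing the increments proves the proposition.
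\end{proof}

Next we express $\psi$ through $\Gamma^A$. Under $\Q$ we replace $\zeta$ by $\bar\lambda\zeta$ in all definitions, so that $\zeta S\psi=\psi$.

\begin{lemma}\label{lem:palm}
Let $A\ni0$ be any finite interval, and let $A':=A\setminus\{0\}$.
\begin{enumerate}
\item Under $\Q$, the vector $\zeta^A$ has density $\Gamma^A_{00}$ with respect to the uniform law, and $\zeta^{A'}$ is uniform.
\item For every finitely supported $w$ that is a function of $\zeta^A$,
$$\E_\Q\big[|\langle w,\psi\rangle|^2\,\big|\,\zeta^A\big]\le\langle w,\Gamma^Aw\rangle/\Gamma^A_{00}.$$
\item Suppose $A\supset[-M\ell,M\ell]$. For $y\in A'$, let $\omega_y:=\zeta_yG^{A'}_{y0}$ and $w:=\delta_y-\bar\omega_y\delta_0$. Then
$$\E_\Q|\psi(y)-\omega_y|^{2/3}\le\E_\Q\big(\langle w,\Gamma^Aw\rangle/\Gamma^A_{00}\big)^{1/3}\le Ce^{-cM}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal $A$ from left to right. At each step $|G_{xx}|<1$ almost surely, by the argument given for $\gamma_x>0$. So $\Gamma_{00}$ is a martingale and $\E\Gamma^A_{00}=1$. It follows that $\E[\Pi_{00}|\cF_A]$ has no atoms, and the first claim in (1) follows from Proposition \ref{prop:elim}(3). The average of $\Gamma^A_{00}$ over $\zeta_0$ is at most $1$, hence equal to $1$ almost surely. This gives the second claim.

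For (2), combine Proposition \ref{prop:elim}(3) with the inequality
$$|\langle w,\psi\rangle|^2\,\Pi_{00}(\{\lambda\})\le\langle w,\Pi(\{\lambda\})w\rangle.$$

The first inequality in (3) follows from (2) and Jensen's inequality. For $z\notin A$, formula \eqref{eq:update} gives $H^A_{yz}-\omega_yH^A_{0z}=\zeta_yG^{A'}_{yz}$. So $\langle w,\Gamma^Aw\rangle\le\Gamma^{A'}_{yy}$ by \eqref{eq:ward}. By H\"older's inequality and (1), the middle term in (3) is at most
$$(\E\Gamma^{A'}_{yy})^{1/3}\big(\E(\Gamma^A_{00})^{1/2}\big)^{2/3}.$$
Now use \eqref{eq:green}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Return to $A=[-N,M\ell]$. The matrix
$$\hat\Gamma_{ij}:=\bar\eta_{x_i}\Gamma^A_{x_ix_j}\eta_{x_j}=\delta_{ij}+2\Re(\eta_{x_i}G^A_{x_ix_j}\eta_{x_j})$$
is real, symmetric and nonnegative. Given $\eta$, let $\hat g$ be a centered real Gaussian vector with covariance $\hat\Gamma$. Its unconditional characteristic function at $\alpha$ is $\E e^{-Y^A/2}$. By Proposition \ref{prop:gbm},
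$$(\hat g_i)_{0\le i\le m}\Longrightarrow\Big(g_i\sqrt{Z(M)/Z(t_i)}\Big)_{0\le i\le m},$$
where the $g_i$ are standard Gaussians, independent of each other and of $B$.

We have $\E\hat g_0^2=1$, both before and in the limit. So the convergence persists after weighting both laws by $\hat g_0^2$. In the limit, this weight turns $g_0^2$ into a chi-square variable with three degrees of freedom, and it gives $B$ the drift $2$ on $[0,M]$. Under the weighted law, $Z(0)/Z(t)$ is therefore distributed as $e^{2X(t)}$ for $t\le M$. Hence $(\hat g_i^2/\hat g_0^2)_{1\le i\le m}$ converges to the limit in the theorem, for every $M$.

Under the weighted law before the limit, $\zeta^A$ has density $\Gamma^A_{00}$, exactly as under $\Q$. Moreover, the conditional second moment of
$$\frac{\eta_{x_i}\hat g_i}{\eta_0\hat g_0}-\omega_{x_i}$$
given $\zeta^A$ is $\langle w,\Gamma^Aw\rangle/\Gamma^A_{00}$, with $w$ as in Lemma \ref{lem:palm}(3). By that lemma, both $|\hat g_i/\hat g_0|$ and $|\psi(x_i)|$ are close to $|\omega_{x_i}|$ in probability when $M$ is large, uniformly in $W$. We conclude by letting $W\to\infty$ and then $M\to\infty$.
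\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\nu:=\ell^{-1}\sum_x|\psi(x)|^2\delta_{x/\ell}$. Define $\nu^K$ in the same way, with $\min(|\psi(x)|^2,K)$ in place of $|\psi(x)|^2$. Let $f$ be continuous with compact support. By part (1) and dominated convergence, the moments of the bounded variable $\nu^K(f)$ converge to those of
$$\int f(t)\,\E_g\min\big(e^{2X(t)}g^2/\chi,K\big)\,dt.$$

Lemma \ref{lem:palm} gives $\E_\Q|\psi(x)|^2\le1$, and the limit in part (1) has mean exactly $1$. So if $x/\ell\to t\ne0$, then
$$\limsup\E_\Q(|\psi(x)|^2-K)_+\le\E\big(e^{2X(t)}g^2/\chi-K\big)_+.$$
Letting $K\to\infty$ shows that $\nu(f)\Rightarrow\chi^{-1}\int fe^{2X}dt$.

It remains to control the tails. Apply Lemma \ref{lem:palm} with $A=[-j\ell,j\ell]$, and recall that $\Gamma^A_{yy}=1$ for $y\notin A$. This gives
$$\E_\Q\big[\nu(j<|t|\le j+1)^{1/2}\big]\le C\,\E(\Gamma^A_{00})^{1/2}\le Ce^{-cj}.$$
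Thus $\nu$ converges in law, as a finite measure, to $\chi^{-1}e^{2X(t)}dt$. Dividing by the total mass finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:dyn}}
In this section $U$ is the kicked rotor. We write $\rho^2=1-1/T$ and $G(\rho):=(S^*-\rho\zeta)^{-1}$. Different powers of $\zeta S$ are orthogonal under a common rotation of the phases, so
\begin{equation}\label{eq:abel}
\E|G(\rho)_{y0}|^2=Tp_T(y).
\end{equation}

\subsection{The stalled distribution}
The squared Hilbert--Schmidt norm of a contraction is at most its trace norm. Apply Theorem \ref{thm:loc} to intervals of length $W^2$, sum over $J$, and average over the starting point in $I$ using translation invariance. This gives
\begin{equation}\label{eq:tail}
\sup_t\E\sum_{|y|>n}|(U^t)_{y0}|^2\le Ce^{-cn/k^2}.
\end{equation}
In particular $\Delta(T)\le Ck^4$. By Wiener's theorem,
$$p_T(y)\longrightarrow p_\infty(y)=\E\sum_\lambda|\Pi_{y0}(\{\lambda\})|^2=\E_\Q\frac{|\psi(y)|^2}{\|\psi\|^2}.$$
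The claims about $p_\infty$ and $\Delta(\infty)$ now follow from Theorem \ref{thm:main}(2), with \eqref{eq:tail} providing uniform integrability.

\subsection{Monotonicity}
\begin{lemma}\label{lem:mono}
$\Delta(T)/T$ is nonincreasing. Also, $\Delta(T')\ge\frac23\Delta(T)$ whenever $T'\ge T\ge2$.
\end{lemma}

\begin{proof}
Let $\phi$ be real and finitely supported. For a diagonal $\zeta$ with $\|\zeta\|<1$, put $s_y=1-|\zeta_y|^2$, $G=(S^*-\zeta)^{-1}$ and
$$\Phi(\zeta):=\frac12\sum_{y,z}s_ys_z|G_{yz}|^2(\phi_y-\phi_z)^2.$$
We show that $\Phi$ is superharmonic in each $\zeta_x$. Let $L$ be column $x$ of $G$ at $\zeta_x=0$, let $d=\zeta_x/(1-\zeta_xL_x)$, and let $w_y=s_y|L_y|^2$ for $y\ne x$. By \eqref{eq:ward2}, $\sum_yw_y=1-|L_x|^2$. Insert \eqref{eq:update} into $\Phi$, and use $s_x|1+dL_x|^2=|1+dL_x|^2-|d|^2$. The result is an affine function of $(d,\bar d)$, plus $|d|^2$ times
$$\frac12\sum_{y,z}w_yw_z(\phi_y-\phi_z)^2-\sum_zw_z\sum_yw_y(\phi_y-\phi_x)^2=-\Big(\sum_yw_y(\phi_y-\phi_x)\Big)^2.$$
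Since $d$ is holomorphic in $\zeta_x$, this proves superharmonicity.

Now let $\zeta$ be the random phases again. Increasing the radii one site at a time shows that $\E\Phi(\rho\zeta)$ is nonincreasing in $\rho$. The passage to infinitely many sites is justified because $\Phi$ is continuous under pointwise convergence when $\|\zeta\|$ stays away from $1$. By \eqref{eq:abel},
$$\E\Phi(\rho\zeta)=\frac1{2T}\sum_{y,z}p_T(y-z)(\phi_y-\phi_z)^2.$$
Take $\phi_y=(n-|y|)_+$, divide by $n$, and let $n\to\infty$. The right side tends to $\Delta(T)/T$, which proves the first claim.

For the second claim, let $\hat n$ be multiplication by $x$. The operator $v:=U^*\hat nU-\hat n$ is a bounded convolution, and $U^{-t}\hat nU^t-\hat n=\sum_{0\le s<t}U^{-s}vU^s$. On translation covariant operators, the expected $(0,0)$ entry is a trace. So $(U^{-s}vU^s)_s$ is a stationary sequence for the corresponding inner product. If $\sigma$ is its spectral measure, summing the geometric series gives
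$$\Delta(T)=\int\frac{1+q}{|1-qz|^2}\,\sigma(dz),\qquad q=1-1/T.$$
Since $|1-qz|^2/q=(1-q)^2/q+|1-z|^2$ decreases in $q$, the function $q\Delta/(1+q)$ is nondecreasing. This gives the second claim.
\end{proof}

Since $\Delta(1)=D$, the lemma gives $\Delta(T)\le k^2T/2$. This completes the upper bound in \eqref{eq:stall}.

\subsection{The lower bound}
By Lemma \ref{lem:mono}, it suffices to show that $\Delta(T)\ge c\ell^2$ at a single time $T=C\ell$.

Let $A':=[-M\ell,M\ell]\setminus\{0\}$. By Theorem \ref{thm:main}(1) and Lemma \ref{lem:palm}(1) and (3), there are constants $M,c_1>0$ such that, for large $k$,
$$\E|G^{A'}_{0y}|\ge2c_1\qquad\text{for all }y\in[\ell/2,\ell].$$
Let $G':=(S^*-\rho\zeta^{A'})^{-1}$. The resolvent identity gives
$$|G^{A'}_{0y}-G'_{0y}|\le(1-\rho)\,\|1_{A'}G^{A'}\delta_0\|\,\|G'\delta_y\|.$$
Since $0\notin A'$, we have $|G^{A'}_{0x}|^2\le\Gamma^{A'}_{xx}$, so the first norm has second moment at most $|A'|$. As in \eqref{eq:abel}, the second norm has second moment at most $T$. Hence the difference has mean at most $\sqrt{|A'|/T}$, which is less than $c_1$ for $T=C\ell$ with $C$ large.

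Finally, $G'=\E[G(\rho)|\cF_{A'}]$. Jensen's inequality and \eqref{eq:abel} give $p_T(y)\ge c_1^2/T$ for $y\in[\ell/2,\ell]$. Therefore $\Delta(T)\ge c\ell^2$. \qed

\section{Appendix}
\subsection{The kicked rotor is diffusive}
The matrix $S$ is symmetric because $J_{-j}=(-1)^jJ_j$. For $|j|>4k$, we have
$$|J_j(k)|\le\frac{(k/2)^{|j|}}{|j|!}\le(e/8)^{|j|}\le e^{-|j|},$$
which is \eqref{eq:band}. By Parseval's identity,
$$\sum_jJ_j(k)^2e^{ijs}=J_0(2k\sin(s/2)).$$
Differentiating twice gives $D=k^2/2$, so (D3) holds with $h(x)=x$ and $\ell=k^2/4$. The bound $|J_0(s)|\le C(1+|s|)^{-1/2}$ gives $\sum_jP_{0j}^2\le Ck^{-1}\log k$, which is (D1).

A step of the chain, divided by $k$, converges in law to the arcsine distribution on $[-1,1]$, whose characteristic function is $J_0$. This gives the first half of (D2). For the second half, Fourier inversion and dominated convergence show that $k(P^5)_{0j}-f_5(j/k)\to0$ uniformly in $j$. Here $f_5$ is the density of a sum of five independent arcsine variables. It is continuous and positive on $(-5,5)$, so we may take $m_0=5$.

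\subsection{Proof of Lemma \ref{lem:poincare}}
We have $\cE(g)=\frac12\sum_{y,z}P(n)_{yz}(g_y-g_z)^2$. Until the last step we omit errors of size $e^{-cW}\|g\|^2$.

Let $n_1:=n+(m_0+2)W$. A path of $m_0$ steps, each of length at most $W$, that starts in $[n_1,\infty)$ stays in the region where $P(n)$ agrees with $P$, by (G1). Apply Cauchy--Schwarz along such paths, and use (D2) and the fact that $P$ is doubly stochastic. This gives
$$\frac{c_0}W\sum_{y,z\ge n_1,\ |y-z|\le W}(g_y-g_z)^2\le2m_0^2\,\cE(g).$$
By chaining overlapping intervals, the variance bound follows for every $J\subset[n_1,\infty)$ with $|J|\le6W$.

Let $\bar g$ be the mean of $g$ on $[n_1,n_1+6W)$. If $J=[j,j+c_0W)$ with $j\ge n$, then (G3) and double stochasticity give
$$c_0\sum_{y\in J}(g_y-\bar g)^2\le4\cE(g)+2\sum_{j+c_0W\le z\le j+2W}(g_z-\bar g)^2.$$
Using this a bounded number of times, from right to left, we get $\sum_{n\le y<n_1+6W}(g_y-\bar g)^2\le C\cE(g)$. This covers the remaining intervals.

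It follows that the means of $g$ on adjacent intervals of length $W$ differ by at most $C\sqrt{\cE(g)/W}$. Since $g$ vanishes beyond $n+\kappa W$, we obtain $\|g\|^2\le C\kappa^3\cE(g)$. This bound also absorbs the omitted errors. \qed

\subsection{Standard inequalities}\label{sec:tools}
Let $Z_j$ be at most $W^C$ complex martingale differences, with $|Z_j|\le s_j\le W^C$ for predictable $s_j$. The Azuma--Hoeffding inequality, applied for each dyadic size of $\sum_js_j^2$, gives
\begin{equation}\label{eq:azuma}
\Big|\sum_jZ_j\Big|^2\prec\sum_js_j^2+W^{-10}.
\end{equation}
If the $Z_j$ are self-adjoint $d\times d$ martingale differences with $\|Z_j\|\le r$, then the matrix Freedman inequality \cite{Tr} states that
\begin{equation}\label{eq:freedman}
\Prb\Big(\Big\|\sum_jZ_j\Big\|\ge t,\ \Big\|\sum_j\E_{j-1}Z_j^2\Big\|\le\sigma^2\Big)\le2d\exp\Big(-\frac{t^2/2}{\sigma^2+rt/3}\Big).
\end{equation}

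Triangular truncation of $d\times d$ matrices has norm at most $C\log(2d)$. This follows by splitting the triangle dyadically into families of rectangles with disjoint rows and columns. It implies the following known stability of the Cholesky factorization; compare \cite{EM}.

\begin{lemma}\label{lem:chol}
If $K$ is a real symmetric $d\times d$ matrix with $\|K\|\le1/2$, then the Cholesky factor $V$ of $1+K$ satisfies $\|V-1\|\le C\log(2d)\|K\|$.
\end{lemma}

\begin{proof}
Let $V_s$ be the Cholesky factor of $1+sK$, so that $\|V_s^{\pm1}\|\le2$ for $s\in[0,1]$. The matrix $V_s^{-1}\dot V_s$ is lower triangular, and its sum with its transpose is $V_s^{-1}KV_s^{-T}$. Hence $\|\dot V_s\|\le C\log(2d)\|K\|$, and we integrate in $s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
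\bibitem{AZ} A. Altland and M. Zirnbauer, Field theory of the quantum kicked rotor, \emph{Phys. Rev. Lett.} 77 (1996).
\bibitem{ABJ} J. Asch, O. Bourget and A. Joye, Localization properties of the Chalker--Coddington model, \emph{Ann. Henri Poincar\'e} 11 (2010).
\bibitem{AJ} J. Asch and A. Joye, Lower bounds on the localisation length of balanced random quantum walks, arXiv:1812.05842.
\bibitem{BDR} S. Bachmann and W. De Roeck, From the Anderson model on a strip to the DMPK equation and random matrix theory, \emph{J. Stat. Phys.} 139 (2010).
\bibitem{Bo} J. Bourgain, Estimates on Green's functions, localization and the quantum kicked rotor model, \emph{Ann. of Math.} 156 (2002).
\bibitem{Bu} M. B\"uttiker, Role of quantum coherence in series resistors, \emph{Phys. Rev. B} 33 (1986).
\bibitem{CCIF} G. Casati, B. Chirikov, F. Izrailev and J. Ford, Stochastic behavior of a quantum pendulum under a periodic perturbation, \emph{Lecture Notes in Physics} 93 (1979).
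\bibitem{CMI} G. Casati, L. Molinari and F. Izrailev, Scaling properties of band random matrices, \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem{CIS} B. Chirikov, F. Izrailev and D. Shepelyansky, Dynamical stochasticity in classical and quantum mechanics, \emph{Sov. Sci. Rev. C} 2 (1981).
\bibitem{D1} R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
\bibitem{D2} R. Drogin, Quantitative Furstenberg theory for large random matrices, arXiv:2608.22543.
\bibitem{DL} L. Dumaz and C. Labb\'e, Anderson localization for the 1-d Schr\"odinger operator with white noise potential, \emph{J. Funct. Anal.} 286 (2024).
\bibitem{EM} A. Edelman and W. Mascarenhas, On Parlett's matrix norm inequality for the Cholesky decomposition, \emph{Numer. Linear Algebra Appl.} 2 (1995).
\bibitem{ER} L. Erd\H{o}s and V. Riabov, The zigzag strategy for random band matrices, preprint (2025).
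\bibitem{FZ} J. Fan and G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
\bibitem{FGP} S. Fishman, D. Grempel and R. Prange, Chaos, quantum recurrences, and Anderson localization, \emph{Phys. Rev. Lett.} 49 (1982).
\bibitem{FM1} Y. Fyodorov and A. Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, \emph{Phys. Rev. Lett.} 67 (1991).
\bibitem{FM2} Y. Fyodorov and A. Mirlin, Statistical properties of eigenfunctions of random quasi 1D one-particle Hamiltonians, \emph{Int. J. Mod. Phys. B} 8 (1994).
\bibitem{GR} P. Ghosal and G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
\bibitem{Go} A. Gogolin, Electron density distribution for localized states in a one-dimensional disordered system, \emph{Sov. Phys. JETP} 44 (1976).
\bibitem{HJS} E. Hamza, A. Joye and G. Stolz, Dynamical localization for unitary Anderson models, arXiv:0903.0028.
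\bibitem{Jo} A. Joye, Fractional moment estimates for random unitary operators, arXiv:math-ph/0411068.
\bibitem{KS} R. Kyng and S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, \emph{Proc. FOCS} (2016).
\bibitem{Ll} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, \emph{J. Phys. C} 2 (1969).
\bibitem{RV} B. Rifkind and B. Vir\'ag, Eigenvectors of the 1-dimensional critical random Schr\"odinger operator, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{SZ} C. Sabot and X. Zeng, A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs, \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{Sc} J. Schenker, Eigenvector localization for random band matrices with power law band width, \emph{Comm. Math. Phys.} 290 (2009).
\bibitem{SB} H. Schulz-Baldes, Perturbation theory for Lyapunov exponents of an Anderson model on a strip, \emph{Geom. Funct. Anal.} 14 (2004).
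\bibitem{Sh} D. Shepelyansky, Localization of quasienergy eigenfunctions in action space, \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem{SW} Y. Shi and L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.
\bibitem{Th} D. Thouless, Maximum metallic resistance in thin wires, \emph{Phys. Rev. Lett.} 39 (1977).
\bibitem{Tr} J. Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} 16 (2011).
\bibitem{YY} H.-T. Yau and J. Yin, Delocalization of one-dimensional random band matrices, preprint (2025).
\bibitem{Y} J. Yin, The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume, arXiv:2611.09776.
\end{thebibliography}

\end{document}
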